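\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathbb{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[$p$-harmonic measure and connectivity]{Absolute continuity of
$p$-harmonic measure and quantitative connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, and let $\Omega$ be an open set with Ahlfors-David regular
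boundary which satisfies the interior Corkscrew condition. We prove that
$p$-harmonic measure is weak-$A_\infty$ with respect to surface measure if and
only if $\pom$ is uniformly rectifiable and $\Omega$ satisfies the weak local
John condition. In particular, the property does not depend on $p$. The case
$p=2$ is a theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa, whose proof
uses the Alt-Caffarelli-Friedman monotonicity formula. We obtain connectivity
from conservation of flux instead.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{s1}
Scale-invariant absolute continuity of harmonic measure can now be described in
purely geometric terms; see the survey \cite{T}. Dahlberg \cite{Da} proved it for
Lipschitz domains, David and Jerison \cite{DJ} for Chord-arc domains, and
Bennewitz and Lewis \cite{BL} for sets with interior big pieces of Lipschitz
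domains. An example of Bishop and Jones \cite{BJ} shows that uniform
rectifiability alone is not enough. Azzam, Hofmann, Martell, Mourgoglou and Tolsa
\cite{AHMMT} identified what must be added to it: a weak form of connectivity,
called the weak local John condition.

We consider the same problem for the $p$-Laplace equation
$\dv(|\nabla u|^{p-2}\nabla u)=0$, $1<p<\infty$. Let $\Omega\subset\ree$ be open,
with Ahlfors-David regular (ADR) boundary and surface measure $\sigma$. Given a
ball $B$ centered on $\pom$, of radius less than $\diam(\pom)$, let $\PP(B)$ be
the class of continuous functions $u\ge0$ on $B$ which are $p$-harmonic in
$B\cap\Omega$ and vanish on $B\setminus\Omega$. Such a function is a subsolution
in $B$, so there is a measure $\mu=\mu_u\geq0$ on $B\cap\pom$ with
\begin{equation}\label{riesz}
\iint|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,=\,-\int\varphi\,d\mu\,,
\qquad\varphi\in C_0^\infty(B)\,.
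\end{equation}
This is the {\it $p$-harmonic measure} of $u$. If $p=2$ and $u$ is a Green
function, it is harmonic measure. We say that $p$-harmonic measure for $\Omega$ is
{\it weak-$A_\infty$} if there are $C,\theta>0$ such that, for all
$u\in\PP(4B)$ and all Borel sets $F\subset\Delta:=B\cap\pom$,
\begin{equation}\label{wA}
\mu_u(F)\,\le\,C\left(\frac{\sigma(F)}{\sigma(\Delta)}\right)^{\theta}\mu_u(2\Delta)\,.
\end{equation}

Our main result follows. The geometric terms are defined in Section \ref{ss1}.

\begin{theorem}\label{tmain}
Let $\Omega\subset\ree$, $n\ge2$, be an open set, not necessarily connected, which
has ADR boundary and satisfies the Corkscrew condition. If $p$-harmonic measure for
$\Omega$ is weak-$A_\infty$ for some $p\in(1,\infty)$, then $\pom$ is uniformly
rectifiable and $\Omega$ satisfies the weak local John condition.
\end{theorem}

The closest earlier result for $p\ne2$ is that of Hofmann, Le, Martell and
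Nystr\"om \cite{HLMN}, which builds on work of Lewis and Vogel \cite{LV}. They
deduce uniform rectifiability from the existence, in every ball, of a $p$-harmonic
measure satisfying a reverse H\"older inequality and a doubling condition at that
scale. Our proof of rectifiability follows theirs. The essential new conclusion is
the connectivity. For $p=2$, it is obtained in \cite{AHMMT} by means of the
monotonicity formula of \cite{ACF}, for which we know no substitute when $p\neq2$.

The converse holds as well, and does not need the Corkscrew condition.

\begin{theorem}\label{t2}
Let $\Omega\subset\ree$, $n\ge2$, be an open set with ADR boundary and with
interior big pieces of Chord-arc domains. Then $p$-harmonic measure for $\Omega$ is
weak-$A_\infty$ for every $p\in(1,\infty)$.
\end{theorem}

Lewis and Nystr\"om proved this for Lipschitz domains \cite{LN1} and for Chord-arc
domains \cite{LN2}, and we use their result. To our knowledge, neither
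Theorem \ref{t2} nor the connectivity in Theorem \ref{tmain} was known for any
$p\ne2$. Together they give the following characterization.

\begin{corollary}\label{c1}
For $\Omega$ as in Theorem \ref{tmain}, the following are equivalent.
\begin{enumerate}
\item $p$-harmonic measure is weak-$A_\infty$ for some $p\in(1,\infty)$.
\item $p$-harmonic measure is weak-$A_\infty$ for every $p\in(1,\infty)$.
\item $\pom$ is uniformly rectifiable, and the weak local John condition holds.
\item $\Omega$ has interior big pieces of Chord-arc domains.
\item The Dirichlet problem for the Laplacian is BMO-solvable, in the sense of \cite{HL}.
\end{enumerate}
\end{corollary}

Indeed, (1) implies (3) by Theorem \ref{tmain}, and (4) implies (2) by
Theorem \ref{t2}. By \cite{AHMMT}, each of (3) and (4) is equivalent to the
weak-$A_\infty$ property of harmonic measure, and by \cite{HL} so is (5).

Two of our steps parallel those of Hofmann and Le \cite{HL}, who were in turn inspired
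by \cite{BL}. They avoid Harnack Chains and doubling by working with one pole $X$
at a time. The ball about $X$ which touches $\pom$ supplies non-degeneracy at one
scale, and a lower bound at one scale improves itself to weak-$A_\infty$. Neither
step needs linearity. The first starts the proof of Theorem \ref{tmain}, and a
nonlinear form of the second gives Theorem \ref{t2}.

The further idea is to follow the flux of $|\nabla u|^{p-2}\nabla u$ from $X$ down
to the boundary, and to measure the part of it that passes through regions which
are not well connected to $X$. This part is almost non-negative, and in one
generation it can grow only by a small error. Such errors would accumulate over
many generations. However, while the boundary stays flat it has only two sides, and
the flux on each side is conserved exactly. An error is therefore committed only
when flatness fails, or when a new side becomes accessible.

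Section \ref{s2} collects known results. Theorem \ref{tmain} is proved in
Section \ref{s3}, and Theorem \ref{t2} in Section \ref{s4}.

\subsection{Notation and Definitions}\label{ss1}
\begin{itemize}
\item Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only
on $n$, $p$ and the constants in the hypotheses. Other dependence is shown by a
subscript.
\item $\sigma:=H^n|_{\pom}$, $\delta(Z):=\dist(Z,\pom)$ and
$\Delta(x,r):=B(x,r)\cap\pom$.
\item $V=V_u:=|\nabla u|^{p-2}\nabla u$.
\item $\vt$ is the continuous function equal to $1$ on $[0,1]$, to $0$ on
$[2,\infty)$, and linear in between.
\end{itemize}

\begin{definition}({\bf ADR} and {\bf UR}).
The set $\pom$ is ADR if $\sigma(\Delta(x,r))\approx r^n$ for $x\in\pom$ and
$0<r<\diam(\pom)$. It is {\it uniformly rectifiable} (UR) if, in addition, a fixed
proportion of each such $\Delta(x,r)$ is covered by the image of an $n$-dimensional
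ball of radius $r$ under a map with uniformly bounded Lipschitz constant.
\end{definition}

\begin{definition}({\bf Corkscrew condition} and {\bf Chord-arc domains}).
$\Omega$ satisfies the {\it Corkscrew condition} if $\Omega\cap B(x,r)$ contains a
ball of radius $cr$ whenever $x\in\pom$ and $0<r<\diam(\pom)$. A {\it Chord-arc
domain} is an NTA domain \cite{JK} with ADR boundary.
\end{definition}

\begin{definition}({\bf Weak local John condition}).
A {\it $c$-carrot path} from $y\in\pom$ to $X\in\Omega$ is a rectifiable path in
$\Omega\cup\{y\}$ on which $\delta(Z)$ is at least $c$ times the length of the part
between $y$ and $Z$. The {\it weak local John condition} holds if, whenever
$X\in\Omega$ and $\delta(X)<\diam(\pom)$, there is a Borel set
$F\subset B(X,C\delta(X))\cap\pom$ with $\sigma(F)\ge c\,\delta(X)^n$, each point of
which is joined to $X$ by a $c$-carrot path.
\end{definition}

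\begin{definition}\label{dibp}({\bf Interior big pieces of Chord-arc domains}).
This means that each $X\in\Omega$ with $\delta(X)<\diam(\pom)$ lies in a Chord-arc
domain $D\subset\Omega$, with uniform constants, such that
$\dist(X,\partial D)\approx\diam(D)\approx\delta(X)$ and
$\sigma(\partial D\cap\pom)\gtrsim\delta(X)^n$.
\end{definition}

\section{Preliminaries}\label{s2}
Throughout, $\pom$ is ADR. It is then uniformly $p$-thick for every $p>1$. Hence
all boundary points are regular, and Maz'ya's estimate and the comparison principle
give the following (see \cite[Chapter 6]{HKM}).

\begin{lemma}\label{lhold}
Let $x\in\pom$ and $0<s\le r\lesssim\diam(\pom)$. If $v\ge0$ is a continuous
subsolution in $B(x,r)$ which vanishes outside $\Omega$, then
$\sup_{B(x,s)}v\lesssim(s/r)^\alpha\sup_{B(x,r)}v$, with a uniform $\alpha>0$.
\end{lemma}

Applying this at the boundary point nearest to $Z$, we obtain:

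\begin{corollary}\label{cdeep}
There is a uniform $c_2\in(0,1/2)$ with the following property. If $v$ is as above
in $B(x,4s)$, and $0<\sup_{B(x,4s)}v\le16\sup_{B(x,s)}v$, then $\delta(Z)\ge c_2s$
at every $Z\in B(x,s)$ with $2v(Z)\ge\sup_{B(x,s)}v$.
\end{corollary}

\begin{lemma}[\cite{EL}; see {\cite[Section 3]{HLMN}}]\label{lEL}
If $u\in\PP(B(x,4r))$, then
$$\frac{\mu(B(x,r))}{r^n}\lesssim\Big(\frac1r\sup_{B(x,2r)}u\Big)^{p-1},\qquad
\Big(\frac1r\sup_{B(x,r)}u\Big)^{p-1}\lesssim\frac{\mu(B(x,2r))}{r^n}\,.$$
\end{lemma}

Solutions obey interior $C^{1,\alpha}$ estimates \cite{To}, and are smooth where
$\nabla u\ne0$. Combining this with Lemma \ref{lEL} and the inequalities of Harnack
and Caccioppoli, we have for $u\in\PP(B)$
\begin{equation}\label{grad}
|\nabla u(Z)|\lesssim\frac{u(Z)}{\delta(Z)}\,,\quad
|V(Z)|\lesssim\frac{\mu(B(Z,5\delta(Z)))}{\delta(Z)^n}\,,\quad
\iint_{B(y,s)}|V|\lesssim s\,\mu(B(y,4s))\,,
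\end{equation}
provided that $Z\in\Omega$, $y\in\pom$, and $B$ contains $B(Z,10\delta(Z))$ and
$B(y,8s)$.

The next lemma is a form of Kato's inequality (compare \cite{BP}).

\begin{lemma}\label{lkato}
Let $v\le u$ be continuous subsolutions in a ball, with measures $\mu_v,\mu_u$
defined by \eqref{riesz}. Then $\mu_v\le\mu_u$ on the set $\{u=v\}$.
\end{lemma}
\begin{proof}
Let $\varphi\ge0$ be a test function and $h:=(1-(u-v)/\eps)_+$. Since
$(V_u-V_v)\cdot\nabla h\le0$, testing with $\varphi h$ gives
$\int\varphi h\,d(\mu_u-\mu_v)\ge-\iint h\,(V_u-V_v)\cdot\nabla\varphi$.
The right side tends to $0$ with $\eps$, because $\nabla u=\nabla v$ a.e.\ on
$\{u=v\}$.
\end{proof}

\begin{lemma}[\cite{LN2}]\label{lLN}
Let $D$ be a Chord-arc domain, and $B$ a ball centered on $\partial D$ of radius
$r\le c\diam(D)$. Let $v>0$ be $p$-harmonic in $D\cap4B$ and vanish continuously on
$\partial D\cap 4B$. Then $\mu_v$ is an $A_\infty$ measure on $\partial D\cap2B$,
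with uniform constants. In particular, if $F\subset\partial D\cap B$ and
$H^n(F)\ge\eps r^n$, then $\mu_v(F)\gtrsim_\eps\mu_v(B)$.
\end{lemma}

Let $\dd$ be a system of dyadic cubes on $\pom$ \cite{Ch,DS}. A cube $Q$ of
generation $k$ has side $\ell(Q)=2^{-k}$ and contains $\Delta(x_Q,c\ell(Q))$. We fix
$C_1$ with $\diam(Q)\le(C_1-9)\ell(Q)$, and set $B_Q:=B(x_Q,C_1\ell(Q))$. Cubes have
thin boundaries: for some $\gamma>0$ and all $0\le\tau\le1$, the set
$\Sigma_Q(\tau)$ of points of $\pom$ within $\tau\ell(Q)$ of both $Q$ and
$\pom\setminus Q$ satisfies
\begin{equation}\label{thin}
\sigma(\Sigma_Q(\tau))\lesssim\tau^\gamma\sigma(Q)\,.
\end{equation}
A family $\mathcal B\subset\dd$ is {\it Carleson} if
$\sum_{Q\in\mathcal B,\,Q\subset R}\sigma(Q)\lesssim\sigma(R)$ for all $R\in\dd$. By
\cite[Lemma IV.1.12]{DS}, it suffices for this that each $R$ has a subset of measure
$\gtrsim\sigma(R)$ whose points lie in boundedly many cubes $Q\in\mathcal B$ with
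$Q\subset R$.

\begin{lemma}[The half-space criterion of \cite{HLMN}]\label{lwhsa}
Call $Q$ {\rm $(\eps,K_0)$-good} if there is a half-space $H$ such that, with
$B:=B(x_Q,\eps^{-2}\ell(Q))$,
$$H\cap B\cap\pom=\emptyset\,,\quad\delta\le\eps\ell(Q)\text{ on }\partial H\cap B\,,
\quad\dist(Q,\partial H)\le K_0\ell(Q)\,.$$
If, for some $K_0$ and every small $\eps$, the remaining cubes form a Carleson
family, then $\pom$ is UR.
\end{lemma}

\begin{lemma}[{\cite[Lemma 2.2]{HMM}}]\label{lcor}
Let $\pom$ be UR, and let $\eta\ll1\ll M$. Then $\dd$ is the disjoint union of a
Carleson family and of subfamilies $S$ with the following properties. Each $S$ has a
top cube containing all its members, and $S$ includes every cube between a member
and the top. The top cubes form a Carleson family. For each $S$ there is an
$\eta$-Lipschitz graph $\Gamma_S$ such that, for $Q\in S$, every point of
$(\pom\cup\Gamma_S)\cap B(x_Q,M\ell(Q))$ is within $\eta\ell(Q)$ of both $\pom$ and
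$\Gamma_S$.
\end{lemma}

\section{Proof of Theorem \ref{tmain}: weak-$A_\infty$ implies UR and weak local John}\label{s3}
Fix $X\in\Omega$ with $r:=\delta(X)<\diam(\pom)$, and a touching point
$\hat x\in\pom$, so that $|X-\hat x|=r$. Let $u$ be the continuous function on $\ree$
which equals $r$ on $\overline{B(X,r/2)}$, vanishes outside $\Omega\cap B(X,2r)$, and
is $p$-harmonic elsewhere. Then $0\le u\le r$ and $u\in\PP(B(\hat x,r/2))$. Write
$\mu=\mu_u$.

Comparison with the radial solution in the touching ball gives
$u(Z)\gtrsim r-|Z-X|$. By Lemma \ref{lEL}, $\mu(B(\hat x,s))\gtrsim s^n$ for
$s\le r/8$, and $\mu(B(\hat x,r/8))\lesssim r^n$. We may therefore choose
$Q_0\in\dd$ with
$$\ell_0:=\ell(Q_0)\approx r\,,\qquad1000B_{Q_0}\subset B(\hat x,r/32)\,,\qquad
\mu(Q_0)\gtrsim\sigma(Q_0)\,.$$
Let $E_0$ be the set of $x\in Q_0$ such that $\mu(B(x,s))\le\Lambda s^n$ for all
$s<r/16$, and $\mu(Q)\ge\sigma(Q)/\Lambda$ for all cubes with $x\in Q\subset Q_0$.
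The first condition fails on a set of $\sigma$-measure $\lesssim r^n/\Lambda$, whose
$\mu$-measure is $\lesssim\Lambda^{-\theta}r^n$ by \eqref{wA}. The second fails on a
set of $\mu$-measure at most $\sigma(Q_0)/\Lambda$. We fix $\Lambda$ so that
$\mu(E_0)\ge\mu(Q_0)/2$. Since $\mu\lesssim\sigma$ on $E_0$, it follows that
$\sigma(E_0)\gtrsim\sigma(Q_0)$.

Let $\T$ be the family of cubes $Q\subset Q_0$ which meet $E_0$, and let $\T^*$
consist of these cubes and their children. By Lemma \ref{lEL} and the bound $u\le r$,
\begin{equation}\label{bounds}
u\lesssim d:=\dist(\cdot,E_0)\,,\qquad\mu(Q)\gtrsim\sigma(Q)\ \ (Q\in\T)\,,\qquad
\mu(100B_Q)\lesssim\sigma(Q)\ \ (Q\in\T^*)\,.
\end{equation}
For $N\ge C_1$, set
$$G_Q^N:=\{Z\in\Omega:\ \delta(Z)>\ell(Q)/N,\ |Z-x_Q|<N\ell(Q)\}\,.$$

\subsection{Uniform rectifiability}
As in \cite{LV,HLMN}, we first bound the Hessian:
\begin{equation}\label{hess}
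\sum_{Q\in\T,\ N\ell(Q)\le\ell_0}I_Q\,\lesssim_N\,\sigma(Q_0)\,,\qquad
I_Q:=\iint_{G^N_Q\cap\{|\nabla u|>1/N\}}|\nabla^2u|^2\,u\,.
\end{equation}
Where $\nabla u\ne0$, let
$A:=|\nabla u|^{p-2}I+(p-2)|\nabla u|^{p-4}\,\nabla u\otimes\nabla u$. Then
$A\nabla u=(p-1)V$ and $\dv(A\nabla\partial_ku)=0$. Put
$\Theta:=\sum_kA\nabla\partial_ku\cdot\nabla\partial_ku\approx|\nabla u|^{p-2}|\nabla^2u|^2$.
Let $\Phi$ be smooth and convex, with $\Phi=0$ near $0$ and $\Phi'\ge1$ on
$[N^{-2},\infty)$. The function $w:=\Phi(|\nabla u|^2)$ is smooth where $u$ is
$p$-harmonic, and $\dv(A\nabla w)\ge2\Phi'\Theta$.

For small $\rho>0$, define on $\Omega$
$$\zeta:=\vt\big(d/(2N^2\delta)\big)\,\vt\big(d/(2\ell_0)\big)\,\big(1-\vt(\delta/\rho)\big)\,.$$
On its support, $u\lesssim_N\delta$ and $|\nabla u|\lesssim_N1$. Integrating by parts
twice,
$$2\iint\zeta^2u\,\Phi'\Theta\,\le\,(p-1)\iint w\,V\cdot\nabla(\zeta^2)
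-2\iint u\zeta\,A\nabla w\cdot\nabla\zeta\,.$$
Since $|A\nabla w\cdot\nabla\zeta|\lesssim\Phi'\Theta^{1/2}|\nabla u|^{p/2}|\nabla\zeta|$
and $|\nabla\zeta|\lesssim_N1/\delta$, Cauchy's inequality yields
$$\iint\zeta^2u\,\Phi'\Theta\,\lesssim_N\iint_{\{\nabla\zeta\ne0\}}\frac{dZ}{\delta(Z)}\,.$$
The parts of the last integral where $\delta\approx\rho$ or $d\approx\ell_0$ are
$\lesssim_N\sigma(Q_0)$ by ADR. On the remaining part,
$2N^2\delta(Z)\le d(Z)\le4N^2\delta(Z)$, so $d(y)\approx_N\delta(Z)$ for all
$y\in\pom\cap B(Z,2\delta(Z))$. Averaging over such $y$ and using Fubini's theorem, we
get the same bound. The sets $G_Q^N$ in \eqref{hess} have bounded overlap, and
$\zeta=1$ on each of them once $\rho$ is small. This proves \eqref{hess}.

Next we show that, given $\eps$, there is an $N$ such that every $Q\in\T$ with
$N\ell(Q)\le\ell_0$ and $I_Q\le\ell(Q)^n/N$ is $(\eps,2C_1+1)$-good. If not, take
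counterexamples $\Omega_j,u_j,Q_j$ with $N_j\to\infty$, and rescale so that
$x_{Q_j}=0$ and $\ell(Q_j)=1$. By \eqref{bounds}, \eqref{grad} and Lemma \ref{lhold},
along a subsequence $\partial\Omega_j$ converges locally to a closed set $E\ni0$, and
$u_j$ converges locally uniformly to a function $u_\infty$ which vanishes on $E$. By
\eqref{bounds} and Lemma \ref{lEL}, $u_\infty(Y)>0$ at some $Y$ with $|Y|\le2C_1$.

Let $O$ be the component of $\ree\setminus E$ containing $Y$. In $O$ the convergence
is locally $C^1$, the limit is positive and non-constant, and $\nabla^2u_\infty=0$
wherever $\nabla u_\infty\ne0$. For $a\ne0$, the set $\{\nabla u_\infty=a\}$ is thus
open and closed in $O$. Hence $u_\infty$ is affine in $O$. As it is positive in $O$
and vanishes on $\partial O$, the set $O$ is a half-space, with $\partial O\subset E$
and $\dist(0,\partial O)\le 2C_1$. The half-space
$\{Z\in O:\dist(Z,\partial O)>\eps/2\}$ then shows that $Q_j$ is good for large $j$, a
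contradiction.

By \eqref{hess}, the cubes of $\T$ which are not good have total measure
$\lesssim_\eps\sigma(Q_0)$. So on half of $E_0$, each point lies in at most $C_\eps$
of them. Given $R\in\dd$, the Corkscrew condition lets us choose $X$ so that
$Q_0\subset R$ and $\ell_0\approx\ell(R)$. The cubes which are not good therefore form
a Carleson family, and $\pom$ is UR by Lemma \ref{lwhsa}.

\subsection{The weak local John condition}
Now $X$ is again arbitrary. We shall choose a small $\lambda>0$. The number $K$ is
large, depending on $\lambda$, and $G_Q:=G_Q^K$.

\smallskip\noindent{\it Accessible sets.}
Let $\A_{Q_0}$ be the component of $G_{Q_0}$ which contains $X$. If $P$ is a child of
$Q\subset Q_0$, let $\A_P$ be the union of the components of $G_P$ which meet $\A_Q$.

Suppose that $\A_{Q_j}\ne\emptyset$ for all the successive cubes
$Q_0\supset Q_1\supset\cdots$ containing a point $x$. Two points in one component of
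$G_Q$ can be joined by a polygonal path of length $\lesssim_K\ell(Q)$ on which
$\delta\ge\ell(Q)/(2K)$. Working backwards from $\A_{Q_k}$, we obtain a path from $X$
made of $k+1$ such pieces, one for each of $Q_0,\dots,Q_k$. Letting $k\to\infty$ along
a diagonal subsequence, we obtain a $c_K$-carrot path between $x$ and $X$. It is thus
enough to prove that
\begin{equation}\label{goal}
\sigma\big(\{x\in E_0:\ \A_Q=\emptyset\text{ for some }Q\ni x,\ Q\subset Q_0\}\big)
\,\le\,\sigma(E_0)/2\,.
\end{equation}

\noindent{\it Fluxes.}
For $Q\in\T^*$ and $Z\notin\pom$, define
$$\chi_Q(Z):=\vt\Big(\frac{\delta(Z)}{\ell(Q)}\Big)\,
\frac{\int_Q\vt\big(|Z-y|/(2\delta(Z))\big)\,d\sigma(y)}
{\int_{\pom}\vt\big(|Z-y|/(2\delta(Z))\big)\,d\sigma(y)}\,.$$
Then $|\nabla\chi_Q|\lesssim1/\delta$, and $\chi_Q$ vanishes outside a compact subset
of $B_Q$. If $P$ runs over the children of $Q\in\T$, then in $\Omega$ the function
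$\chi_Q-\sum_P\chi_P$ is supported in
$$U_Q:=\{Z\in\Omega:\ \ell(Q)/2\le\delta(Z)\le2\ell(Q),\ \dist(Z,Q)\le8\ell(Q)\}\,.$$
We also set $O_Q:=\{Z\in B_Q:\ u(Z)>\lambda\ell(Q)\}$. By \eqref{bounds} and
Lemma \ref{lhold}, $\delta\approx_\lambda\ell(Q)$ on $O_Q$. Hence $O_Q\cup U_Q$ is
contained in $G_Q$, and in $G_P$ for each child $P$. For Borel sets $D\subset\Omega$,
let
$$m_D(Q):=-\iint_DV\cdot\nabla\chi_Q\,,\qquad m(Q):=m_{\Omega\setminus\A_Q}(Q)\,.$$
Thus $m(Q)$ is the flux which reaches $Q$ through the inaccessible region.

\smallskip\noindent{\it Blocks.}
Apply Lemma \ref{lcor} with $\eta\le c_2/100$ and $M\ge100C_1$, both independent of
$\lambda$. If $\Gamma_S=\{t=g(z)\}$ in coordinates $(z,t)$, and $Q\in S$ has center
$x_Q=(z_Q,t_Q)$, define the two sides
$$H_Q^\pm:=\big\{(z,t):\ |z-z_Q|<10C_1\ell(Q),\ \
c_2\ell(Q)/4<\pm(t-g(z))<10C_1\ell(Q)\big\}\,.$$
Each side is connected, and $\delta\approx\ell(Q)$ on it. Moreover,
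\begin{equation}\label{sides}
|Z-x_Q|\le2C_1\ell(Q)\ \text{ and }\ \delta(Z)\ge c_2\ell(Q)
\ \implies\ Z\in H_Q^+\cup H_Q^-\,.
\end{equation}
Two cubes of $S$ have overlapping $+$ sides, and overlapping $-$ sides, if one is a
child of the other. The same is true if they have equal side $\ell$ and are at
distance at most $\ell$.

Let $L$ be an even integer with $C_2/\lambda\le2^L<4C_2/\lambda$, where $C_2$ is a
large uniform constant. Call $Q\in\T$ {\it regular} if $2^L\ell(Q)\le\ell_0$, and $Q$
lies in the same family $S$ as its $L$-th ancestor. By the Carleson conditions in
Lemma \ref{lcor}, the other cubes of $\T$ have total measure $\lesssim L\sigma(Q_0)$.
The {\it type} of a regular cube is the set of signs $s$ for which
$H_Q^s\subset\A_Q$.

We partition $\T$ into {\it blocks} by joining a cube to its parent whenever both are
regular and have the same type. In particular, each irregular cube is a block by
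itself. If a cube and its parent are regular, then the type of the cube contains that
of the parent, since their sides overlap. Along a branch, a run of regular cubes
therefore meets at most three blocks. As $Q_0$ is irregular, the top cubes $R$ of the
blocks satisfy
\begin{equation}\label{tops}
\sum_R\sigma(R)\,\lesssim\,L\,\sigma(Q_0)\,.
\end{equation}
It is important that this bound does not depend on $K$. We need two claims.

\smallskip\noindent{\bf Claim 1}.
There is a uniform $\beta>0$ such that, with $\kappa:=C\lambda^\beta$, the following
hold for $P\in\T^*$.
\begin{enumerate}
\item[(a)] $|V||\nabla\chi_P|$ is integrable, and $m_\Omega(P)=\mu(P)$.
\item[(b)] $\iint_{\{u\le4\lambda\ell(P)\}}|V||\nabla\chi_P|\le\kappa\,\sigma(P)$.
\item[(c)] If $Q\in\T^*$ is $P$ or its parent, and $O'$ is a union of components of
$O_Q$, then $m_{O'}(P)\ge-\kappa\,\sigma(P)$.
\end{enumerate}

\noindent{\bf Claim 2}.
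If $Q$ and $Q'$ belong to the same block, and
$Z\in(O_Q\cup U_Q)\cap(O_{Q'}\cup U_{Q'})$, then $Z\in\A_Q$ if and only if
$Z\in\A_{Q'}$.

\smallskip
Let us deduce \eqref{goal} from the claims. Since $O_P\setminus\A_P$ is a union of
components of $O_P$, Claim 1 gives
\begin{equation}\label{lower}
m(P)\ge-2\kappa\,\sigma(P)\,,\qquad P\in\T^*\,.
\end{equation}
By the maximum principle, the set $\{u>\lambda\ell_0\}$ is connected and contains $X$.
By Lemma \ref{lhold}, applied in the balls $B(y,r/2)$ with $y\in\pom$, it lies in
$G_{Q_0}$. Hence $O_{Q_0}\subset\A_{Q_0}$, and
\begin{equation}\label{start}
m(Q_0)\le\kappa\,\sigma(Q_0)\,.
\end{equation}

Fix a block, and let $D$ be the union of the sets $(O_Q\cup U_Q)\setminus\A_Q$ over
its cubes. By Claim 2, for every $Q$ in the block,
$$D\cap(O_Q\cup U_Q)=(O_Q\cup U_Q)\setminus\A_Q\,.$$
The function $(\chi_Q-\sum_P\chi_P)1_{G_Q\setminus\A_Q}$, where $P$ runs over the
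children of $Q$, is Lipschitz and compactly supported in $\Omega\cap B_Q$. Since
$\dv V=0$ there, we have the exact identity
\begin{equation}\label{add}
m_D(Q)=\sum_Pm_D(P)\,.
\end{equation}
By Claim 1(b), $m_D(Q)\le m(Q)+\kappa\sigma(Q)$. For a child $P$ we have
$O_Q\setminus\A_P\subset O_Q\setminus\A_Q$, and both sets are unions of components of
$O_Q$. So by (b) and (c),
\begin{equation}\label{child}
m(P)\le m_{O_Q\setminus\A_P}(P)+\kappa\sigma(P)
\le m_{O_Q\setminus\A_Q}(P)+2\kappa\sigma(P)\le m_D(P)+3\kappa\sigma(P)\,.
\end{equation}

Now fix $k$ with $2^{-k}<\ell_0$, and remove from each block the cubes of side at most
$2^{-k}$. The {\it exits} of a truncated block are those children of its cubes which
do not belong to it. They partition its top $R$. By \eqref{child} and \eqref{add},
$$\sum_{P\text{ exit}}m(P)\,\le\,m_D(R)+3\kappa\sigma(R)\,\le\,m(R)+4\kappa\sigma(R)\,.$$
We sum over the truncated blocks. The exits which are tops of other truncated blocks
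cancel. The remaining exits partition $Q_0$, and include every cube of $\T$ of side
$2^{-k}$. By \eqref{tops} and \eqref{start}, the sum of $m$ over them is at most
$C\kappa L\sigma(Q_0)$.

If $P\in\T$ and $\A_P=\emptyset$, then $m(P)=\mu(P)\gtrsim\sigma(P)$. Using
\eqref{lower} for all other terms, we conclude that
$$\sum_{P\in\T:\ \ell(P)=2^{-k},\ \A_P=\emptyset}\sigma(P)
\,\lesssim\,\lambda^\beta\log(1/\lambda)\,\sigma(Q_0)\,.$$
If $\A_P$ is empty, then so are the accessible sets of all descendants of $P$. Letting
$k\to\infty$ and fixing $\lambda$ small, we obtain \eqref{goal}. Only the claims
remain to be proved.

\begin{proof}[Proof of Claim 1]
Write $\ell=\ell(P)$. By \eqref{thin}, \eqref{wA} and \eqref{bounds},
$\mu(\Sigma_P(\tau))\lesssim\tau^{\gamma\theta}\sigma(P)$. Let $\tau\le1/9$. For a.e.\
$Z$ with $\delta(Z)\le\tau\ell$ and $\nabla\chi_P(Z)\ne0$, the closed ball of radius
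$4\delta(Z)$ about $Z$ meets both $P$ and $\pom\setminus P$. Hence
$\pom\cap B(Z,5\delta(Z))\subset\Sigma_P(9\tau)$. We use \eqref{grad} and Fubini's
theorem on each dyadic layer in $\delta$, and sum, to get
\begin{equation}\label{layer}
\iint_{\{\delta\le\tau\ell\}}|V||\nabla\chi_P|\,\lesssim\,\tau^{\gamma\theta}\sigma(P)\,.
\end{equation}
The same argument with $\sigma$ in place of $\mu$ shows that
$\iint|\nabla\chi_P|\lesssim\sigma(P)$. Where $\delta>\tau\ell$ and
$u\le4\lambda\ell$, we have $|V|\lesssim(\lambda/\tau)^{p-1}$. Taking
$\tau=\sqrt\lambda$ proves (b).

Integrability in (a) follows from \eqref{layer}. Extend $\chi_P$ by $1_P$ on $\pom$.
It is then locally Lipschitz off the compact set $\Sigma:=\Sigma_P(0)$, and
$\mu(\Sigma)=0$. Insert $\chi_P\,(1-\vt(\dist(\cdot,\Sigma)/\rho))$ in \eqref{riesz}.
By the last bound in \eqref{grad}, the term in which the second factor is
differentiated is $\lesssim\mu(\Sigma_P(C\rho/\ell))$. Letting $\rho\to0$ gives (a).

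For (c), let $a:=\lambda\ell(Q)$ and $h(t):=\min(1,(t-a)_+/a)$. The function
$\chi_P\,h(u)1_{O'}$ is Lipschitz and compactly supported in $\Omega\cap B_Q$.
Therefore
$$-\iint_{O'}h(u)\,V\cdot\nabla\chi_P=\iint_{O'}\chi_P\,h'(u)\,|\nabla u|^p\ge0\,.$$
Since $h(u)=1$ where $u>4\lambda\ell$, (c) follows from (b).
\end{proof}

\begin{proof}[Proof of Claim 2]
We may assume that $Q\ne Q'$. Then both cubes are regular, and lie in the same $S$.
Since $\delta(Z)$ is comparable to both sides, $\ell(Q')\approx_\lambda\ell:=\ell(Q)$,
and $\dist(Q,Q')\lesssim_\lambda\ell$. Call a connected subset of $\Omega$ {\it short}
if $\delta\gtrsim_\lambda\ell$ and $|\cdot-x_Q|\lesssim_\lambda\ell$ on it, with
constants independent of $K$. We shall find a sign $s$ and a short set containing $Z$,
$H_Q^s$ and $H_{Q'}^s$. For large $K$, this set lies in $G_Q\cap G_{Q'}$. Each of the
statements $Z\in\A_Q$ and $Z\in\A_{Q'}$ then says that $s$ belongs to the common type.

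If $Z\in U_Q$, then $Z$ lies in some $H_Q^s$, by \eqref{sides}. If $Z\in O_Q$, we
climb within a level set, much as in the construction of short paths in \cite{AHMMT}.
Let $B_j:=4^jB_Q$ and $J:=L/2+1$. Since $Q$ is regular, $B_J\subset B(\hat x,r/2)$.
Let $W$ be the component of $\{u>\lambda\ell/2\}\cap B_J$ which contains $Z$. It is
short, by \eqref{bounds} and Lemma \ref{lhold}.

The function $v:=(u-\lambda\ell/2)1_W$ is a subsolution in $B_J$, with
$\sup_{B_0}v\ge\lambda\ell/2$ and $\sup_{B_J}v\lesssim2^L\ell$. If $C_2$ is large, this
forces $\sup_{B_{j+1}}v\le16\sup_{B_j}v$ for some $j<J$. By Corollary \ref{cdeep}, $W$
contains a point $Z'\in B_j$ with $\delta(Z')\ge c_24^j\ell$. The ancestor $R$ of $Q$
of side $4^j\ell$ belongs to $S$, so $Z'\in H_R^s$ for some $s$, by \eqref{sides}. The
sides of sign $s$ of the cubes between $R$ and $Q$ join $W$ to $H_Q^s$.

Finally, pass from $Q$ and from $Q'$ to successive ancestors, until these have equal
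side and are at distance at most that side. This takes $\lesssim_\lambda1$ steps, and
happens at the latest at the top of $S$. The sides of sign $s$ of these cubes join
$H_Q^s$ to $H_{Q'}^s$. The union of all the sets used is connected, misses $\pom$ and
contains $Z$. So it lies in $\Omega$, and it is short.
\end{proof}

\section{Proof of Theorem \ref{t2}: big pieces of Chord-arc domains imply weak-$A_\infty$}\label{s4}
We begin with a nonlinear version of the one-scale criterion in \cite{BL,HL}. The
comparison with a subdomain goes back to \cite{DJ}.

\begin{lemma}\label{lone}
There are uniform constants $K\ge16$ and $\eta>0$ with the following property. Let
$u\in\PP(B(y,Ks))$ and $\lambda>0$ satisfy $\mu(B(y,s))\ge\lambda s^n$ and
$\mu(B(y,8s))\le\lambda(8s)^n$. Then, for Borel sets $F\subset\Delta(y,Ks)$,
$$\sigma(\Delta(y,Ks)\setminus F)\le\eta s^n\ \implies\ \mu(F)\gtrsim\lambda s^n\,.$$
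\end{lemma}
\begin{proof}
Multiplying $u$ by a constant, we may take $\lambda=1$. By Lemma \ref{lEL},
$u\lesssim s$ in $B(y,4s)$, and $u(X)\gtrsim s$ at some $X\in B(y,2s)$. By
Lemma \ref{lhold}, $\delta(X)\approx s$. Let $D$ be the domain given by
Definition \ref{dibp}. Fix $K$ and $c_1$ so that
$B(X,2c_1s)\subset D\subset B(y,Ks/2)$.

Let $v$ be the continuous function which equals $\min_{\overline{B(X,c_1s)}}u$ on
$\overline{B(X,c_1s)}$, vanishes outside $D$, and is $p$-harmonic elsewhere. Then
$v\le u$. By the weak Harnack inequality along Harnack Chains of $D$, we have
$v\gtrsim s$ at the points of $D$ at distance $\gtrsim s$ from $\partial D$.

Choose a ball $B'$ centered on $\partial D$, whose radius is a small fixed multiple of
$c_1s$, with $\sigma(B'\cap\partial D\cap\pom)\gtrsim s^n$. Lemma \ref{lEL}, applied
in $D$, gives $\mu_v(B')\gtrsim s^n$. If $\eta$ is small, then
$F':=F\cap B'\cap\partial D$ has $\sigma(F')\gtrsim s^n$. Since $u=v=0$ on $F'$,
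Lemmas \ref{lkato} and \ref{lLN} give $\mu_u(F')\ge\mu_v(F')\gtrsim s^n$.
\end{proof}

The self-improvement is a real variable argument of the kind used in \cite{BL}, which
we give in full. Let $B=B(x,r)$, $\Delta=B\cap\pom$ and $u\in\PP(4B)$. We may assume
that $\mu(2\Delta)=r^n$. For $y\in\frac32\Delta$ and $1\le\rho\le3/2$, set
$$\mathcal M(y):=\sup_{0<t<r/2}t^{-n}\mu(B(y,t))\,,\qquad
\Psi(\lambda,\rho):=\mu\big(\{\mathcal M>\lambda\}\cap\rho\Delta\big)\,.$$

Let $\rho\le5/4$ and $\lambda\ge\lambda_0$, where $\lambda_0$ is large. For each
$y\in\rho\Delta$ with $\mathcal M(y)>\lambda$, there is an $s\le\lambda^{-1/n}r$ such
that $\mu(B(y,s))>\lambda s^n$, while $\mu(B(y,t))\le\lambda t^n$ for $2s\le t<r/2$.
By Vitali's lemma, we can select disjoint balls $B(y_i,Ks_i)$ with
$\Psi(\lambda,\rho)\lesssim\lambda\sum_is_i^n$. On $\Delta(y_i,Ks_i)$ we have
$\mathcal M>a\lambda$, where $a:=(2K)^{-n}$.

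For $z\in\Delta(y_i,Ks_i)$ and $s_i\le t<r/2$, we have
$\mu(B(z,t))\lesssim\lambda t^n$. For large $b$, the weak type $(1,1)$ inequality for
the restriction of $\mu$ to $B(y_i,2Ks_i)$ thus gives
$$\sigma\big(\{\mathcal M>b\lambda\}\cap\Delta(y_i,Ks_i)\big)\,\le\,Cs_i^n/b\,\le\,\eta s_i^n\,.$$
Lemma \ref{lone} applies to $\{\mathcal M\le b\lambda\}\cap\Delta(y_i,Ks_i)$. Summing
in $i$, with $\rho':=\rho+K\lambda^{-1/n}$, we find that
$$\Psi(b\lambda,\rho)\le\Psi(\lambda,\rho)
\le C\big(\Psi(a\lambda,\rho')-\Psi(b\lambda,\rho')\big)
\le C\big(\Psi(a\lambda,\rho')-\Psi(b\lambda,\rho)\big)\,.$$
Hence $\Psi(b\lambda,\rho)\le\frac{C}{C+1}\Psi(a\lambda,\rho')$.

We iterate this inequality, starting from $\rho=1$ and stopping when the level is
comparable to $\lambda_0$. The increments of $\rho$ form a geometric series, whose sum
is at most $1/4$ if $\lambda_0$ is large. Therefore
$\Psi(\lambda,1)\lesssim\lambda^{-\eps}r^n$ for all $\lambda>0$, with a uniform
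$\eps>0$. Since $\mu\lesssim\lambda\sigma$ on $\{\mathcal M\le\lambda\}$, every Borel
set $F\subset\Delta$ satisfies
$$\mu(F)\,\lesssim\,\lambda\,\sigma(F)+\lambda^{-\eps}r^n\,.$$
Optimizing in $\lambda$ gives \eqref{wA} with $\theta=\eps/(1+\eps)$. This proves
Theorem \ref{t2}.

\begin{thebibliography}{AHMMT}
\bibitem[ACF]{ACF} H. W. Alt, L. Caffarelli and A. Friedman, Variational problems with
two phases and their free boundaries, {\it Trans. Amer. Math. Soc.} {\bf 282} (1984).
\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa,
Harmonic measure and quantitative connectivity: geometric characterization of the
$L^p$-solvability of the Dirichlet problem, {\it Invent. Math.} {\bf 222} (2020).
\bibitem[BL]{BL} B. Bennewitz and J. L. Lewis, On weak reverse H\"older inequalities for
nondoubling harmonic measures, {\it Complex Var. Theory Appl.} {\bf 49} (2004).
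\bibitem[BJ]{BJ} C. Bishop and P. Jones, Harmonic measure and arclength,
{\it Ann. of Math.} {\bf 132} (1990).
\bibitem[BP]{BP} H. Brezis and A. Ponce, Kato's inequality when $\Delta u$ is a measure,
{\it C. R. Math. Acad. Sci. Paris} {\bf 338} (2004).
\bibitem[Ch]{Ch} M. Christ, A $T(b)$ theorem with remarks on analytic capacity and the
Cauchy integral, {\it Colloq. Math.} {\bf 60/61} (1990).
\bibitem[Da]{Da} B. Dahlberg, Estimates of harmonic measure,
{\it Arch. Rational Mech. Anal.} {\bf 65} (1977).
\bibitem[DJ]{DJ} G. David and D. Jerison, Lipschitz approximation to hypersurfaces,
harmonic measure, and singular integrals, {\it Indiana Univ. Math. J.} {\bf 39} (1990).
\bibitem[DS]{DS} G. David and S. Semmes, {\it Analysis of and on Uniformly Rectifiable
Sets}, Amer. Math. Soc., 1993.
\bibitem[EL]{EL} A. Eremenko and J. L. Lewis, Uniform limits of certain $A$-harmonic
functions with applications to quasiregular mappings,
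{\it Ann. Acad. Sci. Fenn. Math.} {\bf 16} (1991).
\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\it Nonlinear Potential
Theory of Degenerate Elliptic Equations}, Oxford Univ. Press, 1993.
\bibitem[HL]{HL} S. Hofmann and P. Le, BMO solvability and absolute continuity of
harmonic measure, {\it J. Geom. Anal.} {\bf 28} (2018).
\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, The
weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform
rectifiability, {\it Anal. PDE} {\bf 10} (2017).
\bibitem[HMM]{HMM} S. Hofmann, J. M. Martell and S. Mayboroda, Uniform rectifiability,
Carleson measure estimates, and approximation of harmonic functions,
{\it Duke Math. J.} {\bf 165} (2016).
\bibitem[JK]{JK} D. Jerison and C. Kenig, Boundary behavior of harmonic functions in
non-tangentially accessible domains, {\it Adv. Math.} {\bf 46} (1982).
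\bibitem[LN1]{LN1} J. L. Lewis and K. Nystr\"om, Boundary behaviour for $p$ harmonic
functions in Lipschitz and starlike Lipschitz ring domains,
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 40} (2007).
\bibitem[LN2]{LN2} J. L. Lewis and K. Nystr\"om, Regularity and free boundary regularity
for the $p$-Laplace operator in Reifenberg flat and Ahlfors regular domains,
{\it J. Amer. Math. Soc.} {\bf 25} (2012).
\bibitem[LV]{LV} J. L. Lewis and A. Vogel, Symmetry theorems and uniform rectifiability,
{\it Bound. Value Probl.} (2007).
\bibitem[To]{To} P. Tolksdorf, Regularity for a more general class of quasilinear
elliptic equations, {\it J. Differential Equations} {\bf 51} (1984).
\bibitem[T]{T} X. Tolsa, Interactions between quantitative rectifiability, singular
integrals, and boundary value problems for harmonic functions, arXiv:2607.16457.
\end{thebibliography}

\end{document}
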